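\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{On Additive Twists of Shifted Convolution Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound $\sum d(n)d(n+h)e(\alpha n)$ on the whole of the minor arcs, and its cusp form analogue for every real $\alpha$, with an explicit power saving that is uniform in the shift $h$.
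\end{abstract}
\maketitle

\section{Introduction}

The shifted convolution sums
\[
\sum_{n\le N}\lambda_1(n)\lambda_2(n+h),
\]
in which each $\lambda_j$ is either the divisor function $d$ or the sequence of normalised Hecke eigenvalues of a holomorphic or Maass cusp form for $\SL_2(\ZZ)$, govern the moments of $L$-functions of degree two. For the divisor function and fixed $h$, Estermann \cite{Est} found an asymptotic formula with error $O(N^{11/12+\epsilon})$, and Deshouillers--Iwaniec \cite{DI} lowered the exponent to $\frac23$ by means of sums of Kloosterman sums. To use the sequence $\lambda_1(n)\lambda_2(n+h)$ in an additive problem, or to restrict it to a Bohr set, one needs in addition its Fourier transform
\[
S(\alpha)=\sum_{n\in I}\lambda_1(n)\lambda_2(n+h)e(\alpha n),\qquad e(x)=e^{2\pi i x}.
\]
Here and below $N\ge2$, and $I$ is any subinterval of $[N,2N]$. With a single factor in place of the product the situation is classical. For cusp forms there is square-root cancellation for all $\alpha$, a result going back to Wilton \cite{Wil}, and for the divisor function the sum is large only near rationals of small denominator. This raises the following question.

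\begin{problem}[Twisted additive divisor problem]
Show that $S(\alpha)$ is smaller than $N$ by a power of $N$, uniformly in $1\le h\le N$, for every real $\alpha$ in the case of cusp forms, and for every $\alpha$ on the minor arcs in the case of the divisor function.
\end{problem}

For cusp forms and fixed $h$, Holowinsky's sieve \cite{Hol} saves a small power of $\log N$ without using any cancellation. The strongest spectral result that we know of is due to Grimmelt--Merikoski \cite[Corollary 1.5]{GM}. For a reduced fraction $\alpha=a/r$, with $r$ square-free and coprime to $h$, they bound a smoothed version of the divisor sum by
\begin{equation}\label{eq:GM}
N^{\epsilon}\Bigl(\frac Nr+N^{\frac12}r\bigl(h^{\theta}+(N/r)^{\theta}\bigr)\Bigr),\qquad\theta=\frac7{64}.
\end{equation}
For fixed $h$ this is non-trivial up to $r=N^{0.438}$. Under the Ramanujan--Selberg conjecture it stops just short of $r=N^{1/2}$, which is the size of the denominator needed to approximate a typical real number to within $1/N$.

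A second approach is dynamical. A smoothed version of $S(\alpha)$ is the integral of a pair of automorphic forms against $e(hx)$ along the pair of horocycles $(x+\alpha+i/N,\,x+i/N)$. Marklof--Str\"ombergsson \cite{MS} studied such pairs through Ratner's theorem, and Lindenstrauss--Mohammadi--Wang \cite{LMW} have proved a general equidistribution theorem for them, with a polynomial rate whose exponent is not specified. We expect that some small power saving for $S(\alpha)$ can be extracted from their theorem when $h$ is at most a very small power of $N$. For larger $h$ the character $e(hx)$ oscillates too quickly for this.

In this paper we solve the problem for all $\alpha$ and $h$, with exponents that appear to be the first explicit ones even for $h=1$. We write $A\lesssim B$ if $|A|\ll_\epsilon N^{\epsilon}B$ for all $\epsilon>0$. Implied constants may depend on the cusp forms, but never on $\alpha$, $h$ or $I$.

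\begin{thm}\label{thm:div}
Let $1\le h\le N$, and suppose that $|\alpha-a/r|\le r^{-2}$ with $r\ge1$ and $(a,r)=1$. Then
\[
\sum_{n\in I}d(n)d(n+h)e(\alpha n)\lesssim \frac{N}{r^{1/2}}+N^{\frac{41}{42}}+(Nr)^{\frac12}.
\]
\end{thm}

\begin{thm}\label{thm:cusp}
Let $1\le h\le N$, and suppose that at least one of $\lambda_1,\lambda_2$ comes from a cusp form. Then for every $\alpha\in\RR$
\[
\sum_{n\in I}\lambda_1(n)\lambda_2(n+h)e(\alpha n)\lesssim N^{\frac{41}{42}}.
\]
\end{thm}

Theorem \ref{thm:div} has the shape of Vinogradov's estimate for exponential sums over primes, and it saves a power of $N$ whenever $N^{\kappa}\le r\le N^{1-\kappa}$ for some $\kappa>0$. Some dependence on $r$ is unavoidable, because of the main terms at rational points. For cusp forms one expects the true exponent to be $\frac12$, and we do not come close to this. Since Theorem \ref{thm:cusp} has no exceptional $\alpha$, it controls the correlations of $\lambda_1(n)\lambda_2(n+h)$ with an arbitrary sequence.

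\begin{cor}\label{cor:corr}
In the situation of Theorem \ref{thm:cusp}, every $(b_m)\in\ell^2(\ZZ)$ satisfies
\[
\sum_{k\in\ZZ}\Bigl|\sum_{n\in I}\lambda_1(n)\lambda_2(n+h)b_{n+k}\Bigr|^2\lesssim N^{2-\frac1{21}}\sum_m|b_m|^2.
\]
In particular, if $\lambda$ comes from a holomorphic cusp form and $1\le h,h'\le N$, then
\[
\sum_{n\in I}\lambda(n)\lambda(n+h)\lambda(n+k)\lambda(n+k+h')\ll_\epsilon N^{1-\frac1{63}+\epsilon}
\]
for all but $O_\epsilon(N^{1-1/63})$ integers $1\le k\le N$.
\end{cor}

Our exponent is weakest for those $\alpha$ that lie very near a rational with denominator about $N^{2/7}$. For typical $\alpha$, and in particular around the point $r=N^{1/2}$ at which \eqref{eq:GM} fails, we can do better.

\begin{thm}\label{thm:generic}
Let $1\le h\le N$, and suppose that $|\alpha-a/r|\le r^{-2}$ with $(a,r)=1$ and $N^{1/3}\le r\le N^{2/3}$. Then for every choice of $\lambda_1,\lambda_2$, including $\lambda_1=\lambda_2=d$, we have
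\[
S(\alpha)\lesssim N^{\frac{25}{26}}.
\]
\end{thm}

The proofs use Jutila's circle method \cite{Jut}, with moduli drawn from the Bohr set of those $q$ for which $q\alpha$ is within about $q/N$ of an integer. The points $x$ and $x+\alpha$ are then close to fractions with the \emph{same} denominator, so that modularity leads to a complete exponential sum. There are enough such moduli once $q$ exceeds $N^{2/3}$, and at this size Weil's bound returns exactly the trivial estimate. The saving comes from requiring $q$ to have a factor close to $q^{1/3}$, which thins out the Bohr set only by a logarithm. Factorable moduli were used in Jutila's method by Munshi \cite{Mun}. Our treatment of the resulting bilinear form is modelled on Heath-Brown's $q$-analogue of van der Corput's method \cite{HB1} and on its application to Kloosterman sums by Blomer--Mili\'cevi\'c \cite{BM}. The three theorems need no bound towards the Ramanujan--Selberg conjecture.

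We close the introduction with an application to the additive divisor problem along a Beatty sequence.

\begin{cor}\label{cor:beatty}
Let $\vartheta>1$ be an irrational algebraic number. There is a quadratic polynomial $P_\vartheta$, with leading coefficient $6/\pi^2$, such that
\[
\sum_{m\le x}d(\lfloor\vartheta m\rfloor)\,d(\lfloor\vartheta m\rfloor+1)=xP_\vartheta(\log x)+O_{\vartheta,\epsilon}\bigl(x^{\frac{25}{26}+\epsilon}\bigr).
\]
\end{cor}

\section{Cusp Forms and Eisenstein Series}\label{sec:forms}

Here we collect the facts about automorphic functions on low horocycles that will be needed. Put $G=\SL_2(\RR)$, $\Gamma=\SL_2(\ZZ)$ and
\[
\bu(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\ba(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
\bv(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
A function on the upper half-plane is regarded as a function on $G$ through $g\mapsto g\cdot i$. We abbreviate $z_x=\bu(x)\ba(1/N)$, so that $z_x\cdot i=x+i/N$. The distance from $x$ to the nearest integer is $\|x\|$, and $\overline a$ denotes a multiplicative inverse.

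The height of $g\in G$ is
\[
\cY(g)=\max_{\gamma\in\Gamma}\operatorname{Im}(\gamma g\cdot i)\ge\tfrac{\sqrt3}2 .
\]
It changes by a bounded factor when $g$ is multiplied on the right by an element of a fixed compact set. For $M\ge1$, the number $\cY(x+i/M)$ is the maximum of $(M(cx-a)^2+c^2/M)^{-1}$ over coprime integers $a,c$. Hence it is at most $M$, and for $A>1/M$
\begin{equation}\label{eq:high}
\cY(x+i/M)\ge A\quad\Longrightarrow\quad \|cx\|\le(MA)^{-\frac12}\ \text{ for some } 1\le c\le (M/A)^{\frac12}.
\end{equation}
The set of such $x\in[0,1]$ has measure at most $2/A$, and therefore
\begin{equation}\label{eq:meanheight}
\int_0^1\cY(x+i/M)\,dx\ll\log 2M .
\end{equation}

Fix a basis of the Lie algebra of $G$, acting by right differentiation. We call $F\in C^\infty(\Gamma\backslash G)$ \emph{tame} if $|F|\le\cY^{1/2}$ and $|XF|\le\cY^{1/2}$ for each $X$ in this basis.

Let $(a,q)=1$ and $x,y>0$. Multiplying out, one finds
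\[
\begin{pmatrix}-\overline a&(a\overline a-1)/q\\ q&-a\end{pmatrix}\bu\Bigl(\frac aq+x\Bigr)\ba(y)
=\bu\Bigl(-\frac{\overline a}q-\frac1{q^2x}\Bigr)\ba\Bigl(\frac y{q^2x^2}\Bigr)\bv\Bigl(\frac yx\Bigr).
\]
Take $y=1/N$ and $x=\Delta/(N\xi)$ with $\Delta\ge1$ and $\xi>0$, and put $M=(q\Delta)^2/N$. Then every function $F$ on $\Gamma\backslash G$ satisfies
\begin{equation}\label{eq:flip}
F\bigl(z_{a/q+\Delta/(N\xi)}\bigr)=f\Bigl(-\frac{\overline a}q-\frac{\xi\Delta}M,\,\xi\Bigr),
\end{equation}
where
\[
f(\tau,\xi)=F\bigl(\bu(\tau)\ba(1/M)\ba(\xi^2)\bv(\xi/\Delta)\bigr).
\]
Suppose that $F$ is tame, $M\ge1$ and $\frac14\le\xi\le1$. The matrix $\ba(\xi^2)\bv(\xi/\Delta)$ and its derivative are then bounded, and $\bu(\tau)\ba(1/M)=\ba(1/M)\bu(M\tau)$. It follows that $f$, $M^{-1}\partial_\tau f$ and $\partial_\xi f$ are all $O(\cY(\tau+i/M)^{1/2})$. Writing $f(\tau,\xi)=\sum_{m\in\ZZ}c(m,\xi)e(m\tau)$, we obtain from Parseval's identity and \eqref{eq:meanheight}
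\begin{equation}\label{eq:coeff}
\sum_{m}\Bigl(1+\frac{m^2}{M^2}\Bigr)|c(m,\xi)|^2+\sum_m|\partial_\xi c(m,\xi)|^2\ll\log 2M .
\end{equation}

Each of our sequences $\lambda$ is generated by some $F\in C^\infty(\Gamma\backslash G)$, in the sense that
\begin{equation}\label{eq:generate}
F(z_x)=N^{-\frac12}\sum_{n\in\ZZ}A(n)e(nx),\qquad A(n)=\lambda(n)w(n/N)\quad(n\ge1),
\end{equation}
where $w$ is independent of $N$ and is smooth and positive on $[1,3]$. For a holomorphic cusp form $\phi$ of weight $k$ we take the usual lift $F(g)=j(g,i)^{-k}\phi(g\cdot i)$, for which $w(t)=t^{(k-1)/2}e^{-2\pi t}$. For a Maass cusp form
\[
\phi(x+iy)=y^{\frac12}\sum_{n\ne0}\lambda(n)K_{it_\phi}(2\pi|n|y)e(nx)
\]
we take $F(g)=\phi(g\cdot iC)$. Then $w(t)=C^{1/2}K_{it_\phi}(2\pi Ct)$, which is positive on $[1,3]$ if the constant $C$ is large. In both cases $F$ and its derivatives are bounded, so $F$ is a constant multiple of a tame function.

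For the divisor function we take the completed Eisenstein series at the central point (see \cite[Chapter 3]{Iwa}),
\[
E(x+iy)=y^{\frac12}(\log y+\gamma_0-\log4\pi)+2y^{\frac12}\sum_{n\ne0}d(|n|)K_0(2\pi|n|y)e(nx),
\]
where $\gamma_0$ is Euler's constant. This function and its first derivatives are $O(\cY^{1/2}\log2\cY)$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and put
\[
E_Y=E\cdot\chi(\cY/Y),\qquad 2\le Y\le N .
\]
On the set where $\cY>1$, the function $\log\cY$ is smooth and has bounded derivatives. Thus $E_Y$ is $O(\log N)$ times a tame function. Note that $E_N(z_x)=E(z_x)$ for all $x$.

\section{Proof of the Theorems}\label{sec:proof}

We first prove an estimate for horocycle integrals, and then pass to the sums $S(\alpha)$. We may assume that $N$ is large. The relevant Diophantine data are the norm
\[
|(q,b)|_\alpha=\max\{|q|,\,N|q\alpha-b|\}
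\]
on $\RR^2$ and its minimum $R=R(\alpha)$ on $\ZZ^2\setminus\{0\}$. The ball of radius $T$ has area $4T^2/N$, so $1\le R\le N^{1/2}$ by Minkowski's theorem. Put
\[
\eta(\alpha)=\begin{cases}1/26,& R(\alpha)\ge N^{4/13},\\ 1/42,& R(\alpha)<N^{4/13}.\end{cases}
\]

\begin{thm}\label{thm:horo}
Let $F_1,F_2$ be tame, $\alpha\in\RR$ and $1\le h\le N$, and put
\begin{equation}\label{eq:Phi}
\Phi(x)=F_1(z_{x+\alpha})F_2(z_x)e(hx).
\end{equation}
Then, with $\|\cdot\|_2$ the norm of $L^2(\RR/\ZZ)$,
\[
\int_0^1\Phi(x)\,dx\lesssim N^{-\eta(\alpha)}\bigl(1+\|\Phi\|_2\bigr).
\]
\end{thm}

For $q\ge1$ and an \emph{even} integer $b$, not necessarily coprime to $q$, let
\[
\cA(q,b)=\{a \bmod q:\ (a(a+b),q)=1\}.
\]
The parity of $b$ ensures that $|\cA(q,b)|\ge 3^{-\omega(q)}q$, where $\omega(q)$ is the number of primes dividing $q$. Given $1\le\Delta\le N$, we define
\[
J_{q,b}(\Phi)=\frac1{|\cA(q,b)|}\sum_{a\in\cA(q,b)}\int_2^3\Phi\Bigl(\frac aq+\frac{t\Delta}N\Bigr)dt .
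\]
We need Jutila's approximation \cite{Jut} in a form that remains efficient for a sparse set of moduli.

\begin{prop}[Jutila's circle method]\label{prop:jutila}
Let $\cQ$ be a non-empty set of pairs $(q,b)$ with $b$ even, whose first entries are distinct integers in $[Q_0,N]$, where $Q_0\ge1$. Then every continuous function $\Phi$ on $\RR/\ZZ$ satisfies
\[
\int_0^1\Phi(x)\,dx-\frac1{|\cQ|}\sum_{(q,b)\in\cQ}J_{q,b}(\Phi)\lesssim\Bigl(\frac N{\Delta Q_0|\cQ|}\Bigr)^{\frac12}\|\Phi\|_2 .
\]
\end{prop}

\begin{proof}
Put $\delta=\Delta/N$. The average over $\cQ$ equals $\int_0^1\Phi\Psi$ for a bounded function $\Psi$ of mean one, so it is enough to estimate $\|\Psi-1\|_2$. Modulo a prime power $p^j$, the set $\cA(p^j,b)$ is the complement of at most two classes modulo $p$. The sum of $e(\ell a/p^j)$ over all $a$, or over one class modulo $p$, has absolute value at most $(p^j,\ell)$. By the Chinese remainder theorem,
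\[
\Bigl|\sum_{a\in\cA(q,b)}e(\ell a/q)\Bigr|\le3^{\omega(q)}(q,\ell).
\]
For $\ell\neq0$ the Fourier coefficients of $\Psi$ therefore satisfy
\[
\widehat\Psi(\ell)\lesssim\frac{\min\{1,|\delta\ell|^{-1}\}}{|\cQ|}\sum_{(q,b)\in\cQ}\frac{(q,\ell)}q .
\]
After squaring, we bound one copy of the last sum by $\sum_{q\le N}(q,\ell)/q\ll d(|\ell|)\log N$. This gives
\[
\|\Psi-1\|_2^2\lesssim\frac1{|\cQ|^2}\sum_{(q,b)\in\cQ}\frac1q\sum_{s\mid q}s\sum_{j\ge1}\min\{1,(\delta sj)^{-\frac32}\}\lesssim\frac1{\delta Q_0|\cQ|},
\]
because the sum over $j$ is $O(1/(\delta s))$.
\end{proof}

The remaining ingredients are gathered in the next lemma, which is proved in Section \ref{sec:est}. Part (i) is the main estimate. Part (ii) serves to truncate the Eisenstein series, and part (iii) to insert the sharp cut-off.

\begin{lem}\label{lem:main}
Let $\alpha\in\RR$ and $R=R(\alpha)$.
\begin{enumerate}
\item[(i)] Let $\Phi$ be as in Theorem \ref{thm:horo}. Suppose that $q=q_1q_2\le N$, where $q_2$ is square-free and coprime to $hq_1$, and that $b$ is an even integer with $|\alpha-b/q|\le\Delta/N$. If $M=(q\Delta)^2/N$ lies in $[1,q_2]$, then
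\begin{equation}\label{eq:arc}
|J_{q,b}(\Phi)|^2\lesssim\frac M{q_2}+\frac M{\Delta q_1q_2^{1/2}}.
\end{equation}
\item[(ii)] For $A,B\ge\frac12$ we have
\begin{equation}\label{eq:twoheights}
\meas\{x\in[0,1]:\cY(z_{x+\alpha})\ge A,\ \cY(z_x)\ge B\}\lesssim\frac1{AB}+\frac1{R\sqrt{AB}}.
\end{equation}
\item[(iii)] Let $\nu$ be the measure $\min\{N,|\beta|^{-1}\}\,d\beta$ on $[-\frac12,\frac12]$. For $T\ge1$ we have
\begin{equation}\label{eq:nu}
\nu\{\beta:R(\alpha+\beta)\le T\}\lesssim T/R .
\end{equation}
\end{enumerate}
\end{lem}

To prove Theorem \ref{thm:horo} it remains to choose $\Delta$ and $\cQ$. The choice depends on the size of $R$.

\subsection{Small Denominators}

Here we prove Theorem \ref{thm:horo} when $R\le N^{2/7}$. Let $(r_0,b_0)$ be a vector of norm $R$. We may take $r_0\ge1$, since non-zero vectors with first entry $0$ have norm at least $N$. Put
\[
\Delta=N^{\frac27}/r_0,\qquad P=N^{\frac8{21}},\qquad
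\cQ=\{(2r_0p,\,2b_0p):\ P<p\le2P,\ p\nmid2r_0h\},
\]
where $p$ denotes a prime. Then $\Delta\ge1$, $|\alpha-b_0/r_0|\le\Delta/N$ and $|\cQ|\gg P/\log N$. With $Q_0=r_0P$ we have
\[
\frac N{\Delta Q_0|\cQ|}\lesssim N^{1-\frac27-\frac{16}{21}}=N^{-\frac1{21}}.
\]
We apply \eqref{eq:arc} with $q_1=2r_0$ and $q_2=p$. As $M\asymp N^{1/3}$, its hypotheses hold, and
\[
|J_{q,b}(\Phi)|^2\lesssim N^{\frac13-\frac8{21}}+N^{\frac13-\frac27-\frac4{21}}\ll N^{-\frac1{21}}.
\]
Proposition \ref{prop:jutila} now gives the required bound.

\subsection{Large Denominators}

In the remaining range the moduli are found by counting lattice points. We use the following standard facts; for the last of them compare \cite{HB2}.

\begin{lem}\label{lem:lattice}
Let $\cK\subset\RR^2$ be a compact convex body, symmetric about the origin, and let $\Lambda$ be a lattice of covolume $D$. Let $\mu$ be the least number for which $\mu\cK$ contains a non-zero point of $\Lambda$. The number of non-zero points of $\Lambda$ in $\cK$ is at least $\area(\cK)/(4D)-1$, and it is $O(\area(\cK)/D+1/\mu)$. The number of those that are primitive in $\Lambda$ is $O(\area(\cK)/D+1)$.
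\end{lem}

\begin{proof}
By averaging, some translate of $\frac12\cK$ contains at least $\area(\cK)/(4D)$ lattice points, and their differences lie in $\cK$. If $\cK$ contains two independent lattice vectors, Pick's formula for the convex hull of $\cK\cap\Lambda$ shows that $|\cK\cap\Lambda|\ll\area(\cK)/D$. Otherwise there are at most $2/\mu$ non-zero points, and at most two of them are primitive.
\end{proof}

In particular, for all $T>0$,
\begin{equation}\label{eq:count}
\#\{v\in\ZZ^2:0<|v|_\alpha\le T\}\ll T^2/N+T/R .
\end{equation}

Let $\rho\in\{\frac27,\frac4{13}\}$ and assume that $R\ge N^\rho$. Fix $0<\epsilon<10^{-3}$, let $N$ be large in terms of $\epsilon$, and put
\[
Z=N^\epsilon,\qquad Q=ZN^{1-\rho},\qquad V=Q^2/N,\qquad P=Q^{\frac13}.
\]
Since $Q\ge ZN^{9/13}$, these parameters satisfy
\begin{equation}\label{eq:params}
Q/R\le V/Z,\qquad ZQ^{\frac12}\le V/Z,\qquad V/P\ge N^{\frac2{13}}.
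\end{equation}
Let $\cB$ be the set of non-zero $(k,l)\in\ZZ^2$ with $|(k,l)|_\alpha\le Q$. As $Q/N<\frac12$, every point of $\cB$ has $k\ne0$ and is determined by $k$. The ball defining $\cB$ has area $4V$, and for $t\ge1$ the lattice $\Lambda_t=t\ZZ\times\ZZ$ has covolume $t$.

For each prime $p\in(P,2P]$, Lemma \ref{lem:lattice} and \eqref{eq:params} give $|\cB\cap\Lambda_p|\gg V/p$. A non-zero integer $k$ with $|k|\le Q$ has at most two prime factors exceeding $P$. Hence $\gg V/\log N$ points of $\cB$ have $k$ divisible by some prime $p\in(P,2P]$. From these we discard three kinds of points.

\begin{enumerate}
\item[(a)] Points with $|k|\le Q/Z$. They lie in a body of area $4V/Z$ for which $\mu\ge R/Q$. Their number is $O(V/Z+Q/R)=O(V/Z)$.

\item[(b)] Points with $\gcd(k,l)>Z$. By \eqref{eq:count} their number is
\[
\ll\sum_{Z<g\le Q}\Bigl(\frac V{g^2}+\frac Q{gR}\Bigr)\ll\frac{V\log N}Z .
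\]

\item[(c)] Points with $\gcd(k,l)\le Z$ and $t(k)>Z^4$. Here $t(k)$ is the largest divisor of $k$ composed of primes $\ell$ with $\ell^2\mid k$ or $\ell\mid2h$. It is a square-full number times a divisor of $2h$, so it takes $O(d(2h)T^{1/2})$ values up to any $T$. A point of this kind with $t(k)=t$ is $j$ times a point of $\cB$ that is primitive in $\Lambda_t$, for some $1\le j\le Z$. Summing over the possible values of $t$, and using Lemma \ref{lem:lattice} and \eqref{eq:params}, we find that the number of these points is
\[
\ll Z\sum_{Z^4<t\le Q}\Bigl(\frac Vt+1\Bigr)\ll d(2h)\Bigl(\frac VZ+ZQ^{\frac12}\Bigr)\ll\frac V{Z^{1/2}}.
\]
\end{enumerate}

Thus $\gg V/\log N$ points survive, and half of them have $k>0$. We let $\cQ$ consist of the pairs $(q,b)=(2k,2l)$ formed from these, and we take $\Delta=Z$ and $Q_0=Q/Z$. By (a) we have $|\alpha-b/q|\le Q/(Nk)\le\Delta/N$. Moreover
\begin{equation}\label{eq:largejutila}
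\frac N{\Delta Q_0|\cQ|}\ll\frac{N^2\log N}{Q^3}\ll N^{3\rho-1}.
\end{equation}

Given $(2k,2l)\in\cQ$, choose a prime $p\in(P,2P]$ dividing $k$. Let $q_2$ be the product of the primes that divide $k$ exactly once and do not divide $2hp$, and let $q_1=2k/q_2$. Then $q_2$ is square-free and coprime to $hq_1$, and $p\mid q_1\mid 2p\,t(k)$. Therefore
\[
P<q_1\le4Z^4P,\qquad q_2\ge\tfrac12Z^{-5}Q^{\frac23},\qquad V\le M\le4Z^2V .
\]
Now $VQ^{-2/3}=Z^{4/3}N^{(1-4\rho)/3}$, and $(1-4\rho)/3\le-\frac1{21}$. So $1\le M\le q_2$, and \eqref{eq:arc} yields
\begin{equation}\label{eq:largearc}
|J_{q,b}(\Phi)|^2\lesssim Z^9N^{\frac{1-4\rho}3}.
\end{equation}
For $\rho=\frac27$ the exponents of $N$ in \eqref{eq:largejutila} and \eqref{eq:largearc} are $-\frac17$ and $-\frac1{21}$. For $\rho=\frac4{13}$ both equal $-\frac1{13}$. Since $\epsilon$ is arbitrarily small, Proposition \ref{prop:jutila} completes the proof of Theorem \ref{thm:horo}.

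\subsection{The Eisenstein Series}

Let $F_1,F_2$ generate $\lambda_1,\lambda_2$ as in \eqref{eq:generate}, with coefficients $A_1,A_2$ and weights $w_1,w_2$, and put
\[
U(\alpha)=\int_0^1F_1(z_{x+\alpha})\overline{F_2(z_x)}e(hx)\,dx=\frac1N\sum_{n\in\ZZ}A_1(n)\overline{A_2(n+h)}e(\alpha n).
\]
We claim that
\begin{equation}\label{eq:U}
U(\alpha)\lesssim N^{-\eta(\alpha)}+\iota R(\alpha)^{-\frac12},
\end{equation}
where $\iota=1$ if $\lambda_1=\lambda_2=d$, and $\iota=0$ otherwise.

If $\iota=0$, one of the two functions is bounded. If the other is $E$, we replace it by $E_N$, which does not change the integrand. The integrand has $L^2$-norm $\lesssim1$ by \eqref{eq:meanheight}, and \eqref{eq:U} follows from Theorem \ref{thm:horo}.

Now let $F_1=F_2=E$, and put $Y=N^{2\eta(\alpha)}$. We divide $[0,1]$ into $O(\log^2N)$ sets on which $\cY(z_{x+\alpha})\in[A,2A)$ and $\cY(z_x)\in[B,2B)$, where $A,B\ge\frac12$ are powers of two. On such a set $E(z_{x+\alpha})E(z_x)\lesssim\sqrt{AB}$. Replacing both factors $E$ by $E_Y$ affects only the sets with $AB\ge Y/4$. By \eqref{eq:twoheights}, it changes the integral by
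\[
\lesssim Y^{-\frac12}+R^{-1}.
\]
The new integrand is supported on the sets with $A,B\le2Y$, so by \eqref{eq:twoheights} its squared $L^2$-norm is $\lesssim1+Y/R$. Theorem \ref{thm:horo} bounds the new integral by
\[
\lesssim N^{-\eta(\alpha)}(1+Y/R)^{\frac12}\le N^{-\eta(\alpha)}+R^{-\frac12},
\]
and \eqref{eq:U} is proved.

\subsection{Completing the proofs}

For any interval $I'\subseteq[N,2N]$, orthogonality gives
\begin{align*}
\sum_{n\in I'}A_1(n)\overline{A_2(n+h)}e(\alpha n)
&=N\int_{-1/2}^{1/2}U(\alpha+\beta)\sum_{m\in I'}e(-m\beta)\,d\beta\\
&\ll N\int|U(\alpha+\beta)|\,d\nu(\beta).
\end{align*}
Since $1\le h\le N$, the reciprocal of $w_1(t)w_2(t+h/N)$ and its derivative are bounded on $[1,2]$. By partial summation the same estimate holds for $S(\alpha)$. The measure $\nu$ has mass $O(\log N)$, and \eqref{eq:nu} gives
\[
\int N^{-\eta(\alpha+\beta)}d\nu(\beta)\lesssim N^{-\frac1{26}}+N^{-\frac1{42}}\min\Bigl\{1,\frac{N^{4/13}}R\Bigr\}.
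\]
A dyadic decomposition according to the size of $R(\alpha+\beta)$ gives, in the same way,
\[
\int R(\alpha+\beta)^{-\frac12}d\nu(\beta)\lesssim R^{-\frac12}.
\]
Together with \eqref{eq:U}, this shows that
\begin{equation}\label{eq:final}
S(\alpha)\lesssim N^{\frac{25}{26}}+N^{\frac{41}{42}}\min\Bigl\{1,\frac{N^{4/13}}R\Bigr\}+\iota NR^{-\frac12},
\end{equation}
which contains Theorem \ref{thm:cusp}.

Suppose that $|\alpha-a/r|\le r^{-2}$ with $(a,r)=1$. If $(q,b)\neq0$ and $|q|<r/2$, then $qa-br\neq0$, and so $|q\alpha-b|\ge1/r-|q|/r^2>1/(2r)$. Hence $R\ge\frac12\min\{r,N/r\}$. Inserting this into \eqref{eq:final} proves Theorem \ref{thm:div}. It also proves Theorem \ref{thm:generic}, for there $R\ge\frac12N^{1/3}$, and $\frac{41}{42}+\frac4{13}-\frac13<\frac{25}{26}$.

By Parseval's identity, the first sum in Corollary \ref{cor:corr} is at most $\sup_\alpha|S(\alpha)|^2\sum|b_m|^2$. For the second assertion take $b_m=\lambda(m)\lambda(m+h')$ for $N\le m\le3N$ and $b_m=0$ otherwise. Then $\sum|b_m|^2\lesssim N$ by Deligne's bound $|\lambda(m)|\le d(m)$ \cite{Del}, and Chebyshev's inequality applies.

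We turn to Corollary \ref{cor:beatty}, where implied constants may depend on $\vartheta$. A positive integer $n$ is of the form $\lfloor\vartheta m\rfloor$ precisely when the fractional part $\{-n/\vartheta\}$ is less than $1/\vartheta$. The Erd\H os--Tur\'an inequality \cite[Chapter 1]{Mon}, applied with the non-negative integer multiplicities $d(n)d(n+1)$ and with $L=N^{1/26}$, gives
\[
\sum_{\substack{n\in I\\ \{-n/\vartheta\}<1/\vartheta}}d(n)d(n+1)-\frac1\vartheta\sum_{n\in I}d(n)d(n+1)\lesssim\frac NL+\sum_{1\le j\le L}\frac{|S(j/\vartheta)|}j .
\]
For each $j$, Dirichlet's theorem provides a reduced fraction $a/r$ with $r\le N^{2/3}$ and $|rj/\vartheta-a|\le N^{-2/3}$. Roth's theorem \cite{Roth} gives $|rj/\vartheta-a|\gg(rj)^{-3/2}$, whence $r\ge N^{1/3}$ for large $N$. By Theorem \ref{thm:generic} the right-hand side above is $\lesssim N^{25/26}$. Summing over dyadic intervals, we see that the sum in the corollary equals
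\[
\frac1\vartheta\sum_{n\le\vartheta x}d(n)d(n+1)+O(x^{\frac{25}{26}+\epsilon}).
\]
It remains to insert Estermann's formula \cite{Est}, which states that $\sum_{n\le y}d(n)d(n+1)$ is $y$ times a quadratic polynomial in $\log y$ with leading coefficient $6/\pi^2$, up to an error $O(y^{11/12+\epsilon})$.

\section{Exponential sum and counting estimates}\label{sec:est}

This section contains the proof of Lemma \ref{lem:main}, whose three parts are independent of one another. We begin with the complete sums that occur in part (i). We use Weil's bound in the following form (see \cite{Weil,CP}). If $\psi\in\FF_p(X)$ is non-constant, and its numerator and denominator have degree at most $4$, then the sum of $e(\psi(x)/p)$ over those $x\in\FF_p$ that are not poles is $O(p^{1/2})$, with an absolute constant.

\begin{lem}\label{lem:complete}
Let $q_2$ be square-free and coprime to $hq_1$, let $b$ be even, and put
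\[
K(m,n)=\sum_{a\in\cA(q_2,b)}e\Bigl(\frac{\overline{q_1}\,(ha-m\,\overline{a+b}-n\overline a)}{q_2}\Bigr).
\]
Then for all integers $m,n,n',k$ we have $K(m,n)\ll_\epsilon q_2^{1/2+\epsilon}$ and
\begin{equation}\label{eq:correlation}
\sum_{m\bmod q_2}K(m,n)\overline{K(m,n')}\,e\Bigl(\frac{km}{q_2}\Bigr)\ll_\epsilon q_2^{\frac32+\epsilon}(n-n',q_2)^{\frac12}.
\end{equation}
\end{lem}

\begin{proof}
By the Chinese remainder theorem it suffices to prove both bounds, with absolute constants and without the $\epsilon$, when $q_2=p$ is prime and $\overline{q_1}$ is replaced by an arbitrary $u\in\FF_p^\times$. The first bound is then Weil's, since $h\neq0$ in $\FF_p$ and so the phase has a pole at infinity.

For the second bound write $k=uk_0$, and open the two sums, with variables $a$ and $a'$. Put $x=1/(a+b)$ and $x'=1/(a'+b)$, so that $a=1/x-b$ and $1/a=x/(1-bx)$. The sum over $m$ forces $x'=x-k_0$. The left-hand side of \eqref{eq:correlation} becomes
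\[
p\sum_xe\Bigl(\frac{u(\psi_n(x)-\psi_{n'}(x-k_0))}p\Bigr),\qquad\psi_n(X)=\frac hX-\frac{nX}{1-bX},
\]
where $x$ runs over $\FF_p$ with at most four values, among them all the poles, omitted. If $n=n'$ in $\FF_p$, the trivial bound $p^2$ is sufficient. Otherwise we expand $\psi_n(X)-\psi_{n'}(X-k_0)$ at infinity. If $b=0$ in $\FF_p$, the coefficient of $X$ is $n'-n$. If $b\neq0$, the coefficient of $X^{-1}$ is $(n-n')/b^2$. In both cases the function is non-constant, and Weil's bound gives $O(p^{3/2})$.
\end{proof}

\begin{lem}\label{lem:incomplete}
In the situation of Lemma \ref{lem:complete}, let $1\le M\le q_2\le N$ and $W(t)=(1+t^2)^{-1}$, and put
\[
\Sigma(n,n')=\sum_{m\in\ZZ}W(m/M)K(m,n)\overline{K(m,n')}.
\]
Then $\Sigma(n,n)\lesssim Mq_2$ and $\Sigma(n,n')\lesssim q_2^{3/2}(n-n',q_2)^{1/2}$.
\end{lem}

\begin{proof}
The first estimate follows from the pointwise bound for $K$. For the second we apply Poisson summation modulo $q_2$ and then \eqref{eq:correlation}. Since $\widehat W(t)=\pi e^{-2\pi|t|}$ and $M\le q_2$, the total weight of the dual sum is $\frac M{q_2}\sum_k\widehat W(kM/q_2)\ll1$.
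\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}(i)]
In the definition of $J_{q,b}(\Phi)$ put $t=1/\xi$, so that $\frac13\le\xi\le\frac12$. Define $\xi_1$, which does not depend on $a$, by
\[
\frac aq+\frac\Delta{N\xi}+\alpha=\frac{a+b}q+\frac\Delta{N\xi_1}.
\]
The hypothesis $|\alpha-b/q|\le\Delta/N$ gives $\frac14\le\xi_1\le1$. Both $a$ and $a+b$ are coprime to $q$, so \eqref{eq:flip} applies to both factors of $\Phi$, with the same $M$. If $c_1,c_2$ are the Fourier coefficients attached to $F_1,F_2$ in Section \ref{sec:forms}, then
\begin{multline*}
\Phi\Bigl(\frac aq+\frac\Delta{N\xi}\Bigr)=e\Bigl(\frac{h\Delta}{N\xi}\Bigr)\sum_{m,n\in\ZZ}c_1(m,\xi_1)c_2(n,\xi)\\
\times e\Bigl(-\frac{(m\xi_1+n\xi)\Delta}M\Bigr)e\Bigl(\frac{ha-m\,\overline{a+b}-n\overline a}q\Bigr).
\end{multline*}
This series and those below converge absolutely, as $F_1$ and $F_2$ are smooth.

We have $\cA(q,b)=\cA(q_1,b)\times\cA(q_2,b)$ and $1/q\equiv\overline{q_2}/q_1+\overline{q_1}/q_2\pmod1$. Fix $\xi$ and the class of $a$ modulo $q_1$, and put $s\equiv-\overline{aq_2}\pmod{q_1}$. The sum of the last display over $a$ modulo $q_2$ then has absolute value at most
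\[
\sum_m|c_1(m,\xi_1)|\,|B_m(s,\xi;c_2(\cdot,\xi))|,
\]
where, for a rapidly decreasing sequence $c$,
\[
B_m(s,\xi;c)=\sum_nc(n)\,e\Bigl(\frac{ns}{q_1}-\frac{n\xi\Delta}M\Bigr)K(m,n).
\]
We apply the Cauchy--Schwarz inequality in $m$, with the weight $W(m/M)$, and use \eqref{eq:coeff} for $c_1$. We then apply it in $\xi$ and in $a$ modulo $q_1$. The map $a\mapsto s$ is injective, so by positivity we may let $s$ run over all classes modulo $q_1$. Since $|\cA(q_j,b)|\ge3^{-\omega(q_j)}q_j$, the outcome is
\begin{equation}\label{eq:CS}
|J_{q,b}(\Phi)|^2\lesssim\frac1{q_1q_2^2}\sum_{s\bmod q_1}\int_{1/3}^{1/2}\sum_mW\Bigl(\frac mM\Bigr)|B_m(s,\xi;c_2(\cdot,\xi))|^2d\xi .
\end{equation}

Next we free the coefficients from $\xi$. Every $\varphi\in C^1[\frac13,\frac12]$ satisfies $\sup|\varphi|^2\ll\int(|\varphi|^2+|\varphi'|^2)$. With $\varphi(\zeta)=B_m(s,\xi;c_2(\cdot,\zeta))$ this gives
\[
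|B_m(s,\xi;c_2(\cdot,\xi))|^2\ll\sum_{j=0}^1\int_{1/3}^{1/2}|B_m(s,\xi;\partial_\zeta^jc_2(\cdot,\zeta))|^2d\zeta .
\]
In view of \eqref{eq:coeff}, it is therefore enough to bound the right-hand side of \eqref{eq:CS} with $c_2(\cdot,\xi)$ replaced by a sequence $c$ that is independent of $\xi$ and satisfies $\sum|c(n)|^2\lesssim1$.

We majorise the indicator function of $[\frac13,\frac12]$ by a constant multiple of $(\sin\pi\xi/\pi\xi)^2$, whose Fourier transform is $\max\{0,1-|t|\}$, and we open the square. The sum over $s$ and the integral over $\xi$ leave
\[
\ll\frac1{q_2^2}\sum_{\substack{n\equiv n'\bmod q_1\\ |n-n'|\le M/\Delta}}|c(n)c(n')|\,|\Sigma(n,n')| .
\]
Write $n-n'=jq_1$, so that $(n-n',q_2)=(j,q_2)$. By Lemma \ref{lem:incomplete} and the inequality $2|c(n)c(n')|\le|c(n)|^2+|c(n')|^2$, the last expression is
\[
\lesssim\frac M{q_2}+\frac1{q_2^{1/2}}\sum_{1\le j\le M/(\Delta q_1)}(j,q_2)^{\frac12}\lesssim\frac M{q_2}+\frac M{\Delta q_1q_2^{1/2}}.
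\]
In the last step we used $\sum_{1\le j\le T}(j,q_2)\le d(q_2)T$, which holds for all $T>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}(ii)]
Put $\delta_1=(NB)^{-1/2}$ and $\delta_2=(NA)^{-1/2}$. By \eqref{eq:high}, the set in question is covered by the sets
\[
\{x:\ \|k_1x\|\le\delta_1,\ \|k_2(x+\alpha)\|\le\delta_2\},\qquad 1\le k_1\le N\delta_1,\quad 1\le k_2\le N\delta_2 .
\]
Write $k_1=gl_1$ and $k_2=gl_2$ with $l_1,l_2$ coprime. Multiplication by $g$ preserves the measure on $\RR/\ZZ$, so the displayed set has the same measure as
\[
\{t\in\RR/\ZZ:\ \|l_1t\|\le\delta_1,\ \|l_2(t+g\alpha)\|\le\delta_2\}.
\]
The first condition defines $l_1$ arcs of radius $\delta_1/l_1$ with centres $a_1/l_1$. The second defines $l_2$ arcs of radius $\delta_2/l_2$ with centres $a_2/l_2-g\alpha$. Put $\ell=gl_1l_2$ and $\sigma=l_2\delta_1+l_1\delta_2$. Two arcs can meet only if $|\ell\alpha-j|\le\sigma$ for some integer $j\equiv a_2l_1-a_1l_2\pmod{l_1l_2}$, and $j$ determines the pair of arcs. We also have $\ell=k_1l_2\le N\sigma$. Consequently
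\[
|(\ell,j)|_\alpha\le N\sigma\le2N^2\delta_1\delta_2=T,\qquad\text{where } T=\frac{2N}{\sqrt{AB}}\le4N .
\]
The intersection of the two arcs has measure at most
\[
2\min\Bigl\{\frac{\delta_1}{l_1},\frac{\delta_2}{l_2}\Bigr\}\le\frac{4\delta_1\delta_2}\sigma\le\frac4{\sqrt{AB}\,|(\ell,j)|_\alpha}.
\]
Each $\ell$ arises from $\lesssim1$ triples $(g,l_1,l_2)$. By \eqref{eq:count} and a dyadic decomposition, the total measure is
\[
\lesssim\frac1{\sqrt{AB}}\sum_{0<|v|_\alpha\le T}\frac1{|v|_\alpha}\lesssim\frac1{\sqrt{AB}}\Bigl(\frac TN+\frac1R\Bigr),
\]
which is \eqref{eq:twoheights}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}(iii)]
As $\nu$ has mass $O(\log N)$, we may assume that $T<R/2$. If $|\beta|\le\frac12$ and $R(\alpha+\beta)\le T$, there are integers $q,b$ with
\[
1\le q\le T,\qquad|q\beta+q\alpha-b|\le T/N .
\]
In particular $|q\alpha-b|\le T$. Since $q<R$, we also have $|q\alpha-b|\ge R/N>2T/N$. For given $q$ and $b$, the variable $\beta$ is thus confined to an interval of length $2T/(qN)$ on which $|\beta|\ge|q\alpha-b|/(2q)$. The $\nu$-measure of this interval is at most $4T/(N|q\alpha-b|)$. By the definition of $R$, the numbers $q\alpha-b$ with $0\le q\le T$ and $b\in\ZZ$ are separated from one another by at least $R/N$. The sum of $|q\alpha-b|^{-1}$ over the relevant pairs is therefore $O((N/R)\log N)$, and \eqref{eq:nu} follows.
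\end{proof}

\end{document}
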